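# Bubble trees for the energy-critical wave equation in dimensions four and five and for co-rotational wave maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which numbers and signs of bubbles occur in the soliton resolution of the radial energy-critical wave equation in dimension four and of co-rotational wave maps. Every number of bubbles occurs, both at a finite blow-up time and in infinite time. The signs must all agree for the wave equation and must alternate for wave maps. Consequently, every finite-energy co-rotational wave map with $|\psi(\infty)-\psi(0)|\ge2\pi$ blows up in finite time. The construction also works in dimension five. It disproves, in dimensions four and five, Shen's conjecture that the number of radial bubbles is bounded.

## 1. Introduction

### 1.1 Setting

We study
$$\mathcal P\psi:=\psi_{tt}-\Delta\psi+r^{-2}f(\psi)=0,\qquad \Delta=\partial_r^2+r^{-1}\partial_r, \tag{1.1}$$
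in the following cases.

- **(WM)** Co-rotational wave maps $\mathbb R^{1+2}\to\mathbb S^2$. Here $k=1$, $f(\psi)=\frac12\sin2\psi$, $Q(r)=2\arctan(1/r)$ and $\iota=-1$.
- **(NLW$_d$)**, $d=4,5$. Here $k=\frac{d-2}2$, $f(\psi)=k^2\psi-k(k+1)|\psi|^{2/k}\psi$, $Q(r)=\big(\frac{2r}{1+r^2}\big)^k$ and $\iota=1$. The substitution $u=(k(k+1))^{k/2}r^{-k}\psi$ gives the radial focusing equation $u_{tt}-\Delta_{\mathbb R^d}u=|u|^{4/(d-2)}u$.

The *bubbles* $Q_\lambda=Q(\cdot/\lambda)$ are static solutions. Let $\mathcal P_0$ be the operator (1.1) with $f(\psi)$ replaced by $k^2\psi$. Its solutions, called *free waves*, are $r^k$ times radial linear waves in space dimension $2k+2$. With $L^2=L^2(r\,dr)$, put
$$\|g\|_H^2=\|g_r\|_{L^2}^2+\|g/r\|_{L^2}^2,\qquad \mathcal E=H\times L^2,\qquad \vec\psi=(\psi,\psi_t).$$
Note that $\|g\|_{L^\infty}\le\|g\|_H$.

**Soliton resolution** ([DKM], [DKMM], [JL1], [JL2]). *Let $\psi$ be a finite-energy solution with maximal time $T$, assumed bounded in $\mathcal E$ in the case (NLW$_d$). Then, as $t\to T$,*
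$$\vec\psi(t)=\Big(m_0\pi+\sum_{j=1}^N\sigma_jQ_{\lambda_j(t)},\,0\Big)+\vec\psi^*(t)+o_{\mathcal E}(1). \tag{1.2}$$
*Here $\sigma_j=\pm1$, $m_0\in\mathbb Z$ (with $m_0=0$ for (NLW$_d$)), the $\lambda_j$ are continuous, and $\lambda_{j+1}/\lambda_j\to0$. If $T<\infty$, then $\lambda_1/(T-t)\to0$ and $\vec\psi^*$ is a fixed finite-energy pair with $\psi^*(0)=0$. If $T=\infty$, then $\lambda_1/t\to0$ and $\vec\psi^*$ is a free wave in $\mathcal E$.*

This theorem does not say which $N$ and which signs occur. The question is posed explicitly in [Sh]. Solutions with $N\ge2$ are called *bubble trees*.

### 1.2 Previous results

- For the radial wave equation in dimension three, Shen [Sh] proved that $N\le1$. He conjectured that in every dimension $N$ is bounded by a constant $N(d)$.
- Jendrej [J1] constructed two-bubble trees in dimension six and for wave maps of higher equivariance index. For index $2$, finite-time trees are due to Jendrej–Krieger [JK] and, with any length, to Krieger–Palacios [KP]. For index at least $3$, Hwang–Kim [HK] constructed infinite-time trees of any length.
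- Without radial symmetry, Gu–Jendrej–Zhao [GJZ] constructed four-dimensional solutions with bubbles at distinct, symmetrically placed points. Chen–Holmer–Shen [CHS] constructed three-dimensional two-bubble trees from non-radial excited states.
- For the three equations considered here, one-bubble solutions are known; see for example [KST], [RR], [HR], [Pi]. Jendrej [J2] excluded radial two-bubbles of opposite signs *without radiation* for the wave equation. Rodriguez [Ro] excluded global bubble–antibubble solutions of (WM) *at the threshold energy*.

To my knowledge, for these three equations no solution with $N\ge2$ in (1.2) was known, and no restriction on the signs was known in the presence of general radiation.

### 1.3 New results

**Theorem 1 (classification).** *Consider (WM) or (NLW$_4$). For $N\ge1$ and signs $\sigma_1,\dots,\sigma_N$, the following are equivalent.*

(a) *Some solution with $T<\infty$ satisfies (1.2) with these signs.*

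(b) *Some solution with $T=\infty$ satisfies (1.2) with these signs.*

(c) *$\sigma_{j+1}=\iota\sigma_j$ for $1\le j<N$. That is, the signs are equal for (NLW$_4$) and alternate for (WM).*

**Corollary 2.** *Every finite-energy solution of (WM) whose data satisfy $|\psi(\infty)-\psi(0)|\ge2\pi$ blows up in finite time, in both time directions.*

Indeed, for a forward global solution, (1.2) and Theorem 1 show that the conserved quantity $\psi(t,0)-\psi(t,\infty)=\pi\sum\sigma_j$ lies in $\{0,\pm\pi\}$. The static solutions $0$ and $Q$ show that the corollary is sharp.

**Theorem 3 (construction).** *Consider (WM), (NLW$_4$) or (NLW$_5$). Let $N\ge1$, $0<T\le\infty$, $\delta>0$, and let $\eta:[0,T)\to(0,\infty)$ be continuous. There are a finite-energy solution $\psi$ on $[0,T)$, smooth positive functions $\lambda_1,\dots,\lambda_N$, and $\vec\psi_{\rm rad}\in C([0,\infty);\mathcal E)$ such that, with $\lambda_0=1$,*
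$$\frac{\lambda_j(t)}{\lambda_{j-1}(t)}\le\eta(t),\qquad \Big\|\vec\psi(t)-\Big(\sum_{j=0}^N\iota^jQ_{\lambda_j(t)},0\Big)-\vec\psi_{\rm rad}(t)\Big\|_{\mathcal E}\le\eta(t)$$
*on $[0,T)$. Moreover $\sup_t\|\vec\psi_{\rm rad}(t)\|_{\mathcal E}\le\delta$, and $\vec\psi_{\rm rad}$ is asymptotic in $\mathcal E$ to a free wave as $t\to\infty$.*

For $T<\infty$ and $\eta=(T-t)^2$, this is blow-up with $N$ bubbles and $\vec\psi^*=(Q,0)+\vec\psi_{\rm rad}(T)$. For $T=\infty$ and $\eta=e^{-t}$, it is a global solution with $N+1$ bubbles. Together with the solution $Q$ and the symmetry $\psi\mapsto-\psi$, this proves that (c) implies (a) and (b). It also disproves Shen's conjecture for $d=4,5$.

We do not claim that these solutions are smooth, and we do not classify the signs in dimension five.

### 1.4 The mechanism

This subsection is motivation only. The four-dimensional scale law in [GJZ, Section 2] suggests that a bubble in a background $\psi\approx b(t)r$ obeys
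$$\lambda''\log\frac1\lambda-\frac{\lambda'^2}{2\lambda}\approx b+\text{radiation}.$$
In [GJZ] the term $\lambda'^2/\lambda$ is of lower order. Here it is decisive. The left side equals $(\lambda'\log\frac1\lambda)'+\frac{\lambda'^2}{2\lambda}$, and a rapidly oscillating total derivative can be supplied by radiation of very small energy. What remains is that the time average of $\lambda'^2/(2\lambda)$ equals $b$.

If $b>0$, this has solutions with arbitrarily small $\lambda$, so the bubble can be held in place by vibration, like Kapitza's inverted pendulum. If $b<0$, it has none. Sections 2–4 make the first statement rigorous, and Section 5 the second.

Several tools come from elsewhere. Using $r$ as the evolution variable is classical in one-dimensional control theory. Our choice of $\lambda$ resembles the Nash–Kuiper corrugations. Producing a prescribed scale by radiation goes back to [KST] and [Pi]. Virial functionals localized at the scale of a bubble are used in [J1], [JL1] and [JL2].

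**Notation.** We write $\partial=(\partial_t,\partial_r)$, $y=r/\lambda$, $\Lambda=y\partial_y$ and $\varsigma(y)=\min(y,1/y)$. Put
$$J=-\Lambda Q,\qquad \mathcal L=-\Delta_y+y^{-2}f'(Q).$$
Then $\mathcal LJ=0$, and $J=k2^ky^{-k}(1+O(y^{-2}))$ at infinity. Let $\psi^\sharp=\psi$ for (NLW$_d$) and $\psi^\sharp=\pi-\psi$ for (WM). This is a symmetry of (1.1), and $Q^\sharp=(2y)^k+O(y^{k+2})$ at zero. Fix a smooth nonincreasing cutoff $\chi$, equal to $1$ on $[0,\frac12]$ and compactly supported in $[0,1)$.

## 2. Solving outward from the axis

Let $\Omega=\{0<r<t\}$ and $\square=\partial_r^2-\partial_t^2$. The *triangle* of $(t,r)\in\Omega$ is
$$\triangle(t,r)=\{(t',r'):0<r'\le r-|t'-t|\}\subset\Omega.$$
Let $U$ be $\Omega$ or a triangle, and put $\mathcal KG(t,r)=\frac12\iint_{\triangle(t,r)}G$. If $G$ is continuous and bounded on triangles, then $\mathcal KG\in C^1$, $\square\mathcal KG=G$, and
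$$(\partial_r\pm\partial_t)\mathcal KG(t,r)=\int_0^rG(t\pm(r-s),s)\,ds. \tag{2.1}$$

A *barrier* is a function $m\ge0$ in $C^2(U)$ such that, on each triangle, $\square m$ is bounded and $m,\partial m\to0$ uniformly as $r\to0$. It satisfies $m=\mathcal K\square m$.

**Lemma 4.** *Let $\phi\in C^1(U)$ with $\mathcal P\phi$ continuous. Suppose that a barrier $m$ and a continuous $V\ge0$ satisfy*
$$|f'(\phi+z)-\tfrac14|\le r^2V\ \text{ for }|z|\le r^{-1/2}m,\qquad \square m\ge Vm+r^{1/2}|\mathcal P\phi|.$$
*Then there is $w\in C^1(U)$ with $\mathcal P(\phi+r^{-1/2}w)=0$ and*
$$|w|\le m,\qquad |(\partial_r\pm\partial_t)w|\le(\partial_r\pm\partial_t)m,\qquad|\square w|\le\square m. \tag{2.2}$$
*The value of $w$ at a point depends only on $\phi$ in the triangle of that point.*

*Proof.* The equation for $w$ is
$$\square w=G(w):=r^{-3/2}\big(f(\phi+r^{-1/2}w)-f(\phi)\big)-\frac w{4r^2}+r^{1/2}\mathcal P\phi.$$
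On $|w|\le m$, the map $G$ has Lipschitz constant $V$, and $|G(w)|\le\square m$. So the iterates $w_0=0$, $w_{n+1}=\mathcal KG(w_n)$ satisfy $|w_n|\le m$ and
$$|w_{n+1}-w_n|\le(\mathcal KV)^n\mathcal K(r^{1/2}|\mathcal P\phi|).$$
By induction, the partial sums of the right side are at most $m$. Thus $w_n$ converges pointwise, and the limit satisfies $w=\mathcal KG(w)$ by dominated convergence. It is therefore continuous, hence $C^1$, and (2.1) gives (2.2). The iterates depend only on $\phi$ in the triangle. ∎

## 3. Inserting one bubble

Let $I=(0,T)$. Write $h=O_1(X)$ if $|h|+r|\partial h|\lesssim X$. We say that $\Psi\in C^1(\Omega)$ has *trace* $b$ if $b$ is smooth and **positive** on $I$ and
$$\Psi=b(t)r^k+O_1(r^{k+1})\quad\text{as }r\to0,\text{ locally uniformly in }t\in I.$$

**Proposition 5.** *Let $\Psi\in C^1(\Omega)$ be a solution with trace $b$. Let $p\ge3$ and let $\eta:I\to(0,\infty)$ be continuous. There are smooth positive functions $\lambda\le\eta$ and $\rho\le\frac14\min(1,t,T-t)$ on $I$, and $g\in C^1(\Omega)$ vanishing outside $\{t<T,\ r<\rho(t)\}$, such that:*

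(a) *$\|(g-Q_\lambda,g_t)(t)\|_{\mathcal E}\le\eta(t)$ on $I$;*

(b) *$\mathcal P(\Psi+g)$ is continuous, and $|\mathcal P(\Psi+g)|\le\eta(t)r^p$ for $t\in I$;*

(c) *$(\Psi+g)^\sharp$ has trace $(2/\lambda)^k$.*

*Proof.* **Step 1: parameters.** Take a smooth positive $\rho\le\frac14\min(1,t,T-t)$ with $|\rho^{(i)}|\le\frac12$ for $1\le i\le6$. Such a $\rho$ exists below any positive continuous function: sum a partition of unity with small coefficients. The set $\{r\le\rho(t)\}$ contains the triangles of its points.

In this proof, implicit constants may depend on $\Psi$, on $p$, and locally boundedly on $t\in I$. They do **not** depend on the choice of $\rho$. Hence any quantity $\lesssim\rho^\alpha$ with $\alpha>0$ can be made smaller than a prescribed positive continuous function. We use this finitely many times.

Set
$$\varepsilon=\rho^{2p+10},\qquad \ell=|\log\varepsilon|,\qquad r_1=\varepsilon^{4/3},\qquad \nu=\frac2{2-k}\in\{2,4\}.$$
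Choose $\theta$ with $\theta'=1/\varepsilon$. With a constant $c_0>0$ fixed in Step 3, define
$$\lambda=q^\nu,\qquad q=\varepsilon\sqrt{b/c_0}\,(2+\sin\theta). \tag{3.1}$$
Then $\lambda\simeq\varepsilon^\nu$, $\lambda^{2-k}\simeq\varepsilon^2$, and $|\lambda^{(i)}|\lesssim\varepsilon^{\nu-i}$ for $i\le6$.

**Step 2: the inner approximation.** We have $\lambda^2\partial_t^2Q_\lambda=\lambda\lambda''J-\lambda'^2(J+\Lambda J)$. The function $\Theta_2=-y^2J/4$ solves $\mathcal L\Theta_2=J+\Lambda J$. Let $\Theta_1$ be the solution of $\mathcal L\Theta_1=-J$ that is $O(y^{k+2})$ at zero. Wherever $J\ne0$ it satisfies
$$yJ^2(\Theta_1/J)'=\int_0^yJ(s)^2s\,ds.$$
Integrating for $y\ge2$ gives
$$\Theta_1=\begin{cases}y\log y+c_1y+O(y^{-1}\log^2y),&k=1,\\ c_1y^{3/2}+O(y^{1/2})\ \text{ with }c_1>0,&k=3/2.\end{cases} \tag{3.2}$$
These expansions may be differentiated with $\Lambda$. Put
$$\psi_{\rm in}=Q(y)+\psi_{\rm cor},\qquad\psi_{\rm cor}=\lambda\lambda''\Theta_1(y)+\lambda'^2\Theta_2(y).$$
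For $r\le r_1$ we have $\psi_{\rm cor}=O_1(\ell r^k)$ and $|\partial_t^2\psi_{\rm cor}|\lesssim\ell\varepsilon^{-2}r^k$. By construction,
$$\mathcal P\psi_{\rm in}=\partial_t^2\psi_{\rm cor}+r^{-2}\big(f(Q+\psi_{\rm cor})-f(Q)-f'(Q)\psi_{\rm cor}\big).$$
Since $f\in C^2$,
$$|\mathcal P\psi_{\rm in}|\lesssim\ell\varepsilon^{-2}r^k+\ell^2r^{2k-2}\qquad(r\le r_1). \tag{3.3}$$

**Step 3: the matching coefficient.** If $k=3/2$, put $S=0$. If $k=1$, use Poisson's logarithmic solution:
$$S=\partial_r\,\frac2\pi\int_0^\pi\lambda(t+r\cos\alpha)\log(r\sin^2\alpha)\,d\alpha.$$
Applying $\Delta-\partial_t^2$ to the integrand gives $r^{-1}\partial_\alpha\big(\lambda'(t+r\cos\alpha)\sin\alpha\,\log(r\sin^2\alpha)\big)$. The integral therefore solves the two-dimensional wave equation, and $\mathcal P_0S=0$ for $r>0$. Explicitly,
$$S=\frac2\pi\int_0^\pi\Big(\frac{\lambda(t+r\cos\alpha)}r+\lambda'(t+r\cos\alpha)\cos\alpha\,\log(r\sin^2\alpha)\Big)d\alpha. \tag{3.4}$$
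For $r\simeq r_1$, Taylor's formula gives
$$S=\frac{2\lambda}r+\lambda''r(\log r+\text{const})+O_1(\ell\varepsilon^{-2}r^3),$$
because the odd powers of $\cos\alpha$ integrate to zero.

Comparing with (3.2), we obtain in both cases
$$\psi_{\rm in}=S+B(t)r^k+O_1(\ell\varepsilon^{2/3}r^k)\qquad(r\simeq r_1), \tag{3.5}$$
where, for an absolute constant $c_2$,
$$B=\lambda''(c_2-\log\lambda)-\frac{\lambda'^2}{2\lambda}\quad(k=1),\qquad B=c_1\lambda^{-1/2}\lambda''\quad(k=\tfrac32).$$
To check (3.5), divide the discarded terms by $r^k$. For $k=1$ they are bounded by $\varepsilon^6r^{-4}+\ell^2\varepsilon^2r^{-2}\lambda+\ell\varepsilon^{-2}r^2$. For $k=\frac32$ they are bounded by $\varepsilon^6r^{-3}+\varepsilon^4r^{-1}$. A time derivative costs $\varepsilon^{-1}\lesssim r^{-1}$.

Now write $B=\Gamma'+2c_0q'^2$, where
$$\Gamma=\lambda'(c_2-\log\lambda),\ \ c_0=1\quad(k=1),\qquad \Gamma=4c_1qq',\ \ c_0=4c_1\quad(k=\tfrac32).$$
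This fixes $c_0$. By (3.1), $2c_0q'^2=b(1+\cos2\theta)+O(\varepsilon/\rho)$. With $\Phi=\Gamma+\frac12\varepsilon b\sin2\theta$, we get
$$B=b+\Phi'+e,\qquad|e|+\varepsilon|e'|\lesssim\varepsilon/\rho,\qquad|\Phi^{(i)}|\lesssim\ell\varepsilon^{1-i}\quad(i\le4). \tag{3.6}$$

**Step 4: the outer approximation.** Let $n_k^{-1}=\int_0^\pi\sin^{2k}\alpha\,d\alpha$ and
$$\begin{aligned}W&=n_kr^k\int_0^\pi\Phi'(t+r\cos\alpha)\sin^{2k}\alpha\,d\alpha\\&=(2k-1)n_kr^{k-1}\int_0^\pi\Phi(t+r\cos\alpha)\sin^{2k-2}\alpha\cos\alpha\,d\alpha.\end{aligned} \tag{3.7}$$
Since $r^{-k}W$ is an average of plane waves, $\mathcal P_0W=0$. Put $Z=S+W$ and $\psi_{\rm out}=\Psi+Z$. For $r\simeq r_1$ we have $W=\Phi'r^k+O_1(\ell\varepsilon^{-2}r^{k+2})$. So (3.5) and (3.6) give
$$\psi_{\rm in}-\psi_{\rm out}=O_1(\ell\varepsilon^{2/3}r^k)\qquad(r\simeq r_1). \tag{3.8}$$

For $r_1/2\le r\le\rho$, formulas (3.4) and (3.7) give
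$$|Z|\lesssim r^k\zeta,\quad\text{where }\zeta=\frac{\varepsilon^2}{r^2}+\frac{\ell\varepsilon}r,\qquad\qquad\frac{|Z|}r+|\partial Z|\lesssim\ell\Big(1+\frac{\varepsilon^2}{r^2}\Big). \tag{3.9}$$
Since $|\Psi|\lesssim r^k$ and $|f'(x)-k^2|\lesssim|x|^{2/k}$,
$$|\mathcal P\psi_{\rm out}|=r^{-2}|f(\Psi+Z)-f(\Psi)-k^2Z|\lesssim r^k(\zeta+\zeta^3). \tag{3.10}$$

At the outer edge there is a better bound:
$$|Z|+|\partial Z|\lesssim\ell^2(\varepsilon/\rho)^{1/2}\qquad(\rho/2\le r\le\rho). \tag{3.11}$$
Indeed, up to terms $O(\ell\varepsilon/\rho)$, the derivative $\partial Z$ is a sum of integrals $\int_0^\pi X'(t+r\cos\alpha)h(\alpha)\,d\alpha$ with $X\in\{\lambda',\Phi\}$. Here
$$|X|+\varepsilon|X'|\lesssim\ell\varepsilon,\qquad |h|+|h'|\sin\alpha\lesssim\ell+|\log\sin\alpha|.$$
Let $\alpha_0=(\varepsilon/\rho)^{1/2}$. The two end intervals of length $\alpha_0$ contribute $O(\ell^2\alpha_0)$. On the rest, write $X'=-(r\sin\alpha)^{-1}\partial_\alpha X$ and integrate by parts. This gives $O(\ell^2\varepsilon/(\rho\alpha_0))$ and proves (3.11).

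**Step 5: an exact solution for $r\le\rho$.** We use the following gluing rule. Suppose $\phi_1,\phi_2$ are bounded, the cutoff $\tilde\chi$ satisfies $|\partial^i\tilde\chi|\lesssim r^{-i}$ for $i\le2$, and $\phi_1-\phi_2=O_1(X)$ in the transition region. Then
$$\mathcal P(\tilde\chi\phi_1+(1-\tilde\chi)\phi_2)=\tilde\chi\mathcal P\phi_1+(1-\tilde\chi)\mathcal P\phi_2+O(r^{-2}X), \tag{3.12}$$
with a continuous error supported in that region.

Let $\phi=\chi(r/r_1)\psi_{\rm in}+(1-\chi(r/r_1))\psi_{\rm out}$. Fix $t_*\in I$ and work on $\triangle(t_*,\rho(t_*))$. There $\rho,\varepsilon,\lambda$ are comparable to their values at $t_*$, and we use those values in the bounds below.

By (3.3), (3.8), (3.10) and (3.12), $|\mathcal P\phi|$ has a continuous majorant $E(r)$ with
$$E\lesssim(\ell\varepsilon^{-2}r^k+\ell^2r^{2k-2})\mathbf 1_{r\lesssim r_1}+r^k(\zeta+\zeta^3)\mathbf 1_{r\gtrsim r_1}.$$
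For $|z|\le r^k$ we also have $|f'(\phi+z)-k^2|\le r^2V_1(r)$, with $V_1$ continuous and
$$V_1\lesssim\frac{\lambda^2}{(\lambda^2+r^2)^2}+\ell^2+\zeta^2\mathbf 1_{r\gtrsim r_1}.$$
For (WM) this uses the $\pi$-periodicity of $f$. Direct integration gives
$$\int_0^\rho rV_1\,dr\lesssim1,\qquad\int_0^\rho r^{1-k}E\,dr\lesssim\ell\varepsilon^{-2}r_1^2+\varepsilon^6r_1^{-4}+\ell^3\varepsilon\lesssim\ell\varepsilon^{2/3}.$$

Let $\mu\ge0$ solve the Volterra equation
$$\mu(r)=\frac1{2k}\int_0^rs\big(1-(s/r)^{2k}\big)\big(V_1\mu+s^{-k}E\big)(s)\,ds.$$
Then $\mu''+\frac{2k+1}r\mu'=V_1\mu+r^{-k}E$. Gronwall's inequality gives $\mu+r\mu'\lesssim\int_0^rs^{1-k}E\,ds$. In particular $\mu\le1$ when $\rho$ is small, and $\mu=O(r^k)$ as $r\to0$. Hence $m=r^{k+1/2}\mu$ is a barrier, and
$$\square m=\big((k^2-\tfrac14)r^{-2}+V_1\big)m+r^{1/2}E.$$

Lemma 4 applies, and the solutions on different triangles agree. We obtain an exact $C^1$ solution $\phi+z$ on $\{r<\rho(t)\}$ with
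$$z=O_1(\ell\varepsilon^{2/3}r^k). \tag{3.13}$$
For fixed $\rho$ we also have $z=O_1(r^{k+1})$ as $r\to0$, locally uniformly in $t$.

**Step 6: conclusion.** Set $g=\chi(r/\rho)(\phi+z-\Psi)$, extended by zero. It is $C^1$ on $\Omega$, including across $t=T<\infty$, because $\rho\to0$ there. Near the axis $\Psi+g=Q(y)+\psi_{\rm cor}+z$, which proves (c).

The function $\mathcal P(\Psi+g)$ is supported in $\rho/2\le r\le\rho$. By (3.11)–(3.13) it is $\lesssim\rho^{-2}\ell^2(\varepsilon/\rho)^{1/2}\lesssim\rho^{p+1}$. This proves (b).

For $r\le r_1/2$ we have $g-Q_\lambda=O_1(\ell r^k)$. For $r\ge r_1/2$, the function $g$ obeys the second bound in (3.9). Finally,
$$\|Q_\lambda\|_{H(r\ge r_1/2)}\lesssim\varepsilon^{2/3},\qquad \|\partial_tQ_\lambda\|_{L^2(r\le1)}\lesssim\ell\varepsilon.$$
So the norm in (a) is $\lesssim\ell(\rho+\varepsilon^{2/3})$, which proves (a). ∎

## 4. Proof of Theorem 3

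We may assume $\delta,\eta\le1$. It suffices to obtain $\|\vec\psi_{\rm rad}\|_{\mathcal E}\lesssim\delta$. In this section constants depend only on $N$.

Translate time so that the interval is $[t_0,T)$, where $t_0\ge4$ will be chosen depending only on $N$. Extend $\eta$ by a constant to $(0,t_0]$.

**A global barrier.** Choose $p\ge3$ such that $|f'(x)-\frac14|\le p-1$ for $|x|\le6N+7$. Put
$$m=e^{r-t}\Big(\frac r{1+r}\Big)^p.$$
On $\Omega$ we have $r^{-1/2}m\le1$ and
$$(\partial_r+\partial_t)m=\frac{pm}{r(1+r)},\qquad\frac{pm}{r^2}\le\square m=\frac{p^2-p+2pr^2}{r^2(1+r)^2}\,m\le\frac{p^2m}{r^2}. \tag{4.1}$$

**Iteration.** Start with $\Psi_0=Q^\sharp$, which has trace $2^k$. Given $\Psi_{j-1}$, apply Proposition 5 with
$$\eta_j=\min(\eta/N,\ \eta\lambda_{j-1},\ \delta2^{-p}e^{-t})$$
to obtain $\lambda_j$ and $g_j$. Then $r^{1/2}|\mathcal P(\Psi_{j-1}+g_j)|\le\delta m/r^2$.

Apply Lemma 4 on $\Omega$, with barrier $\delta m$ and $V=(p-1)/r^2$. It gives $w_j$ such that
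$$\Psi_j=(\Psi_{j-1}+g_j+r^{-1/2}w_j)^\sharp$$
is a solution. Since $r^{-1/2}w_j=O_1(r^{5/2})$ at the axis, $\Psi_j$ has trace $(2/\lambda_j)^k$. So the iteration continues.

By induction, one of $\Psi_j$ and $\Psi_j^\sharp$ equals $Q+\sum_{i\le j}\iota^i(g_i+r^{-1/2}w_i)$. Since $|g_i|\le\pi+1$, all values stay in the range used to choose $p$.

We thus have a solution $Q+G+r^{-1/2}w$ on $\Omega$. Here $G=\sum_{j\le N}\iota^jg_j$ is supported in $r\le\frac14$, and $w=\sum_{j\le N}\iota^jw_j$ satisfies (2.2) with barrier $N\delta m$.

**Extension outside the cone.** Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $Y=\vartheta(t-r)r^{-1/2}w$, extended by zero. Then
$$\mathcal P_0Y=r^{-1/2}\Big(-\vartheta\,\square w+2\vartheta'(\partial_r+\partial_t)w+(k^2-\tfrac14)r^{-2}\vartheta w\Big).$$
By (2.2) and (4.1), $|\mathcal P_0Y|\lesssim\delta r^{-5/2}m\,\mathbf 1_{r<t}$. Hence, for $t\ge4$,
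$$\|\vec Y(t)\|_{\mathcal E}\lesssim\delta,\qquad\|\mathcal P_0Y(t)\|_{L^2}\lesssim\delta t^{-2}.$$

Let $\tilde\psi=Q+G+Y$. Its error $\mathcal P\tilde\psi$ is supported in $1\le t-r\le2$ and has $L^2$ norm $\lesssim\delta t^{-2}$. Also $|\tilde\psi|\lesssim t^{-1/2}$ for $r\ge t-2$. We solve
$$\mathcal P_0h=-\mathcal P\tilde\psi-\mathbf 1_{r\ge t-2}\,r^{-2}\big(f(\tilde\psi+h)-f(\tilde\psi)-k^2h\big)$$
backward from zero data at $t=\infty$, by Duhamel's formula.

Work in the ball $\sup_{t\ge t_0}t\|\vec h(t)\|_{\mathcal E}\le C\delta$. There the right side is Lipschitz from $H$ to $L^2$ with constant $O(t^{-1-1/k})$. By the linear energy estimate, the Duhamel map is a contraction of this ball for suitable $C$ and large $t_0$.

The source is supported in $r\ge t-2$. By finite speed of propagation, so is $h$. Therefore $\psi=\tilde\psi+h$ solves (1.1) for all $t\ge t_0$ and $r>0$.

Put $\psi_{\rm rad}=Y+h$. Its $\mathcal E$ norm is $O(\delta)$. Since $\mathcal P_0\psi_{\rm rad}\in L^1_tL^2$, it is asymptotic to a free wave. The identity $\psi=Q+G+\psi_{\rm rad}$ and Proposition 5(a) give the estimates of the theorem.

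Finally, $\vec\psi$ is continuous in the energy topology on $[t_0,T)$. On compact subintervals, $r^{-k}(\psi-\psi(t,0))$ and its first derivatives are bounded near the axis, by the trace condition. So the equation holds across the axis, and $\psi$ is the solution given by the usual Cauchy theory. ∎

## 5. Rigidity of the signs

We now prove that each of (a) and (b) in Theorem 1 implies (c). Thus $k=1$. Suppose that (1.2) holds and that $\sigma_{j+1}=-\iota\sigma_j$ for some $j$. Take the largest such $j$. Changing the sign of $\psi$, we may assume $\sigma_{j+1}=1$ and $\sigma_j=-\iota$.

We choose, in this order, a large $R$, a large $K>2R$, and a small $\beta>0$. Constants $C$ depend only on $N$. The symbol $o(1)$ refers to $n\to\infty$ with these parameters fixed, and is uniform in time. We write $\mathcal R$ for any quantity bounded by $C_{R,K}\beta^2+o(1)$.

### 5.1 Rescaling and modulation

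Let $t_n\to T$ and $\mu_n=\beta\lambda_j(t_n)$. Consider the solutions
$$\psi_n(t,r)=\psi(t_n+\mu_nt,\mu_nr)-m_0\pi-\sum_{i\le j}\sigma_iQ(0),\qquad|t|\le3,\quad r\le2.$$
The times $t_n+\mu_nt$ tend to $T$. The $\mathcal E$ norm of the radiation on $r\le2\mu_n$ tends to zero. For $T=\infty$, this is the standard fact that free waves concentrate near the light cone. Hence $\|\partial_t\psi_n\|_{L^2(r\le2)}=o(1)$.

It follows that $\lambda_j(t_n+\mu_nt)/\lambda_j(t_n)\to1$ uniformly. Otherwise, along a subsequence, there are times at which this ratio equals a fixed number other than $1$. The functions $\psi_n$ at those times and at time $0$ then have different limits, although their difference tends to zero in $L^2(r\le2)$.

Dropping the index $n$, we get from (1.2)
$$\psi=\Psi+Q_{\lambda(t)}+\Sigma+o(1)\quad\text{in }H(r\le2),\qquad\Psi=-Q^\sharp(\beta r)=-2\beta r+O(\beta^3). \tag{5.1}$$
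Here $\lambda=o(1)$, and $\Sigma$ is the sum of the bubbles of index at least $j+2$. Their scales are $o(\lambda)$.

By the choice of $j$, we have $\iota\Sigma\ge0$. For (NLW$_4$), all terms of $\iota\Sigma$ are positive. For (WM), $\iota\Sigma$ is an alternating sum of decreasing positive terms.

Write $\langle u,v\rangle=\int uv\,y\,dy$. Since $J=2/y+O(y^{-3})$,
$$|J+\Lambda J|\le C\min(y,y^{-3}),\qquad\langle J+\Lambda J,J\rangle=\tfrac12(yJ)^2\big|_0^\infty=2.$$
Put $\mathcal Z=(J+\Lambda J)(\chi(y/R)-\chi(Ry))$. Then $\langle\mathcal Z,J\rangle\ge\frac32$ for large $R$. By the implicit function theorem, we may change $\lambda$ by a factor $1+o(1)$ so that $\lambda\in C^1$ and
$$g:=\psi-Q_\lambda\quad\text{satisfies}\quad\langle g,\mathcal Z\rangle=0.$$

By (5.1), on $r\le2$ the quantities $\|g\|_{L^\infty}$, $\|g_r\|_{L^2}$ and $\|g\|_{H(y\ge1/2)}$ are at most $C$. Also $g\to0$ in $H^1$ on compact subsets of $\{y>0\}$, and for large $n$
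$$\iota g\ge-o(1)\quad(y\le\tfrac12),\qquad|g|\le C\beta\quad(y\ge\tfrac12). \tag{5.2}$$

Set $\kappa=\lambda'$, $v=\lambda\psi_t$, $ds=dt/\lambda$ and $\mathcal N=f(Q+g)-f(Q)-f'(Q)g$. In the variables $(s,y)$,
$$g_s=v-\kappa J+\kappa\Lambda g,\qquad v_s=-\mathcal Lg-y^{-2}\mathcal N+\kappa(1+\Lambda)v. \tag{5.3}$$
Differentiating the orthogonality condition gives
$$\langle v,\mathcal Z\rangle=\kappa\big(\langle J,\mathcal Z\rangle+o(1)\big),\qquad\text{so that }\kappa=o(1). \tag{5.4}$$

### 5.2 The weighted norm

Define a weight $a(y)$ by $a(1)=1$ and $\Lambda a=\gamma a$, where $\gamma$ is smooth and nonincreasing with the following values:

- $\gamma=2$ on $(0,1]$, with a fixed transition on $[1,2]$;
- $\gamma=\frac12$ on $[2,K]$;
- $\gamma=\frac12\chi\big(\log(y/K)/\log C_*\big)^2$ for $y\ge K$, where $C_*$ is a large absolute constant.

Thus $a'\simeq a/y\simeq\min(y,y^{-1/2})$ for $y\le K$. We have $a\simeq K^{1/2}$ for $y\ge K/12$, and $a$ is constant for $y\ge C_*K$. Put
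$$\mathcal D=\kappa^2+\int_{r\le2}\Big(a'v^2+a'g_y^2+\frac a{y^3}g^2\Big)y\,dy,$$
$$A=\int_0^{1/2}(\iota g)_+^3\,dy,\qquad\|g\|_R^2=\int_{1/R}^R|g|^2dy.$$
Since $a\le y^2$, and $\varsigma\le1/R$ outside $[1/R,R]$,
$$\int_{r\le2}\frac a{y^2}\,\varsigma g^2dy\le R^{-1}\mathcal D+\|g\|_R^2. \tag{5.5}$$

Fix $\varphi=\omega^2$ with $0\ne\omega\in C_c^\infty(-1,1)$, and write
$$[X]=\int\varphi(t)X(t)\,\frac{dt}{\lambda(t)}.$$
For each $n$, $[\mathcal D]$ is finite. From now on, $\chi$ without an argument means $\chi(r)$.

The first lemma handles the far region, where $\mathcal D$ does not control $v$.

**Lemma 6.** *If $\mathfrak s(y)$ is supported in $y\ge K/2$ and $|\Lambda^i\mathfrak s|\le CK^{1/2}y^{-2}$ for $i\le2$, then*
$$\big[\,|\kappa\langle v,\mathfrak s\chi\rangle|\,\big]\le CK^{-1/4}[\mathcal D]+\mathcal R.$$

*Proof.* Fix $|t|\le1$. A dyadic partition of unity gives
$$\langle v,\mathfrak s\chi\rangle=K^{1/2}\lambda(t)\sum_\varrho Y_\varrho(t),\qquad Y_\varrho(\tau)=\int\psi_t(\tau,r)h_\varrho(r)\frac{dr}r.$$
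The sum is over dyadic $\varrho\in[K\lambda(t)/2,2]$. Each $h_\varrho$ is independent of $\tau$, is supported in $[\varrho/4,\varrho]$, and satisfies $|h_\varrho^{(i)}|\le C\varrho^{-i}$ for $i\le2$.

Let $\mathcal B=\{|\tau-t|\le\varrho,\ \varrho/4\le r\le\varrho\}$. Since $\lambda'=o(1)$, we have $r\ge K\lambda(\tau)/12$ on $\mathcal B$. The equation $\psi_{tt}=\Delta g+O(|g|/r^2)$ gives
$$\int_{|\tau-t|\le\varrho}|Y_\varrho'|\,d\tau\le C\varrho^{-3}\iint_{\mathcal B}|g|\,dr\,d\tau.$$
Next average $Y_\varrho$ against a smooth bump of mass one on this time interval. Use $\psi_t=g_t+O(|\kappa|/r)$ and integrate the term $g_t$ by parts. The average is at most $C\varrho^{-3}\iint_{\mathcal B}(|g|+|\kappa|)$. Hence the same bound holds for $|Y_\varrho(t)|$.

By Cauchy–Schwarz,
$$K^{1/2}|\kappa Y_\varrho|(t)\le CK^{3/4}\frac{\kappa(t)^2}\varrho+CK^{1/4}\varrho^{-3}\iint_{\mathcal B}(\kappa^2+g^2).$$
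Multiply by $\varphi(t)$, sum over $\varrho$, and integrate in $t$. The first term gives at most $CK^{-1/4}[\kappa^2]$. In the second, use $\varphi(t)\le2\varphi(\tau)+C\varrho^2$ and Fubini's theorem. It gives at most
$$CK^{1/4}\int_{-3}^3\int_{K\lambda/12}^2(\varphi+r^2)\frac{\kappa^2+g^2}{r^2}\,dr\,d\tau\le CK^{-1/4}[\mathcal D]+\mathcal R,$$
by $a\simeq K^{1/2}$ and (5.2). ∎

### 5.3 A Morawetz estimate

**Lemma 7.** *If $R,K$ are large and $\beta$ is small, then $[\mathcal D]\le C\big[\kappa^2+A+\|g\|_R^2\big]+\mathcal R$.*

*Proof.* Put
$$c=\frac a{2y}+\frac{a'}3,\qquad\mathcal M=\langle v,(ag_y+cg)\chi\rangle.$$
Since $\|\psi_t\|_{L^2(r\le2)}=o(1)$, we have $\mathcal M=o(1)$. Hence $[\lambda\mathcal M']=-\int\varphi'\mathcal M\,dt=o(1)$. Differentiating at fixed $r$ gives
$$\begin{aligned}\lambda\mathcal M'={}&\big\langle\Delta_yg-y^{-2}(f(Q+g)-f(Q)),(ag_y+cg)\chi\big\rangle+\langle v,(av_y+cv)\chi\rangle\\&-\kappa\langle v,(aJ'+cJ)\chi\rangle-\kappa\big\langle v,((\Lambda a)g_y+(yc)'g)\chi\big\rangle.\end{aligned} \tag{5.6}$$
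The first line is understood after integration by parts. In that form, the identity holds for finite-energy solutions by mollification away from the axis. A cutoff at the axis contributes nothing in the limit, since $a=y^2$ there.

*The first line.* Let $\mathcal F(y,g)=\int_0^g(f(Q+x)-f(Q))\,dx$. Terms in which a derivative falls on $\chi$ are $\lambda\mathcal R$, by (5.1). The other terms are
$$\int\chi\Big(-\frac{ya'}6v^2-\frac{5ya'}6g_y^2+\frac{(yc')'}2g^2+\Big(\frac ay\Big)'\mathcal F+\frac ay\partial_y\mathcal F-\frac cy\,g\big(f(Q+g)-f(Q)\big)\Big)dy,$$
where $\partial_y\mathcal F$ is taken at fixed $g$.

Since $f'(Q+x)=1+O(\varsigma^2+x^2)$, both $2\mathcal F$ and $g(f(Q+g)-f(Q))$ equal $g^2+O(\varsigma g^2+g^4)$. Also $y\partial_y\mathcal F=O(\varsigma g^2)$. The resulting coefficient of $g^2$ is
$$\frac{(yc')'}2+\frac12\Big(\frac ay\Big)'-\frac cy=\frac a{y^2}\Big(\frac{\gamma-1}2-\Big(\frac12+\frac\gamma3\Big)\Big(1-\frac{(\gamma-1)^2}2\Big)+O(|\Lambda\gamma|+|\Lambda^2\gamma|)\Big).$$
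The polynomial in $\gamma$ equals $-\frac1{12}$ at $\gamma=2$ and is at most $-\frac12$ on $[0,\frac12]$. For large $C_*$, the coefficient is therefore at most $-a/(12y^2)$ outside $[1,2]$. On $[1,2]$ it is bounded. So the first line of (5.6) is at most
$$-\frac1{12}(\mathcal D-\kappa^2)+C\int_{r\le2}\frac a{y^2}(\varsigma g^2+g^4)\,dy+\lambda\mathcal R.$$
The term with $\varsigma$ is bounded by (5.5). By (5.2), the quartic term is at most $CA+(C\beta^2+o(1))\mathcal D$.

*The term with $J$.* Split it using $\chi(y/K)$. We have $|aJ'+cJ|\le Ca\varsigma/y$ and $\int_0^Ka\varsigma^2dy\le C$. So the inner part is at most $C|\kappa|\mathcal D^{1/2}$. Lemma 6 applies to the outer part.

*The last term.* It is supported in $y\le C_*K$. There $|(yc)'|\le C\sqrt\gamma\,a/y$, because $|\Lambda\gamma|\le C\sqrt\gamma$. By Cauchy–Schwarz, the term is at most $CK|\kappa|\mathcal D=o(1)\mathcal D$.

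Apply $[\,\cdot\,]$ to (5.6) and absorb the small multiples of $[\mathcal D]$. ∎

### 5.4 The remainder is small near the bubble

**Lemma 8.** *Given $R$, for all sufficiently large $K$ we have $[\|g\|_R^2]\le R^{-1}[\mathcal D]+o(1)$.*

*Proof.* For complex functions $g,v$ on $I_K=(1/K,K)$ and $\kappa\in\mathbb C$, put
$$\mathcal D_K=|\kappa|^2+\int_{I_K}\min(y,y^{-1/2})\big(|v|^2+|g'|^2+y^{-2}|g|^2\big)y\,dy.$$

*Claim.* Given $\epsilon>0$, the following holds for all large $K$. If $\xi\in\mathbb R$ and $\langle g,\mathcal Z\rangle=0$, then
$$\|g\|_R^2\le\epsilon\mathcal D_K+K\Big(\|i\xi g-v+\kappa J\|_{L^2(I_K)}^2+\|i\xi v+\mathcal Lg\|_{H^{-1}(I_K)}^2\Big). \tag{5.7}$$

Suppose not. Take counterexamples with $K\to\infty$ and $\|g\|_R=1$. Then $\mathcal D_K\le1/\epsilon$, and both residuals tend to zero. The first residual shows that $\xi$ is bounded.

Pass to a subsequence along which $\xi$ and $\kappa$ converge, $v$ converges weakly in $L^2_{\rm loc}$, and $g$ converges weakly in $H^1_{\rm loc}$ and locally uniformly. The limit satisfies
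$$\|g\|_R=1,\quad\langle g,\mathcal Z\rangle=0,\quad\mathcal D_\infty<\infty,\quad i\xi g=v-\kappa J,\quad i\xi v=-\mathcal Lg.$$

If $\xi\ne0$, then $\mathcal Lv=\xi^2v$. So $X=y^{1/2}v$ solves $-X''+O(y^{-2})X=\xi^2X$. A nonzero solution has the form $c_+e^{i\xi y}+c_-e^{-i\xi y}+o(1)$ at infinity, with $(c_+,c_-)\ne0$. This is incompatible with $\int_1^\infty y^{-1/2}|X|^2dy<\infty$. Hence $v=0$.

So $\mathcal Lg=0$, whatever the value of $\xi$. Solutions not proportional to $J$ grow like $y$, which $\mathcal D_\infty<\infty$ excludes. Thus $g$ is a multiple of $J$, and orthogonality gives $g=0$. This contradiction proves the claim.

Now apply (5.7) to the Fourier transforms in $s$ of $\omega g$, $\omega v$ and $\omega\kappa$, and integrate in $\xi$. By (5.3), the residuals are the transforms of
$$\omega\kappa\Lambda g+\lambda\omega'g\qquad\text{and}\qquad\omega\kappa(1+\Lambda)v-\omega y^{-2}\mathcal N+\lambda\omega'v.$$
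On $I_K$ we have $\kappa=o(1)$ and $|\mathcal N|\le o(1)|g|$. So the squared norms of the residuals, integrated in $s$, are at most $o(1)([\mathcal D]+1)$. Since $\mathcal D_K\le C\mathcal D$, Plancherel's theorem gives the lemma when $\epsilon$ is a small multiple of $1/R$. ∎

Lemmas 7 and 8 together give
$$[\mathcal D]\le C[\kappa^2+A]+\mathcal R. \tag{5.8}$$

### 5.5 The balance of forces

Let
$$F=\langle v,J\chi\rangle=\int\psi_t\,yJ\chi\,dr=\frac d{dt}\int\psi\,yJ\chi\,dr+\kappa\int\psi\,(J+\Lambda J)\chi\,y\,dy.$$
The last term is $O(|\kappa|)=o(1)$. The integral $\int\psi\,yJ\chi\,dr$ converges uniformly to the constant $2\int\Psi\chi\,dr$. Integrating by parts in time, we conclude that
$$\int\varphi F'\,dt=o(1).$$

On the other hand, the equation and $\mathcal LJ=0$ give
$$F'=\int g\,(2\chi'\partial_r+\Delta\chi)(\lambda^{-1}J)\,r\,dr-\frac\kappa\lambda\langle v,(J+\Lambda J)\chi\rangle-\frac1\lambda\int J\mathcal N\chi\frac{dy}y.$$
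On the support of $\chi'$, we have $\lambda^{-1}J\to2/r$ in $C^1$ and $g\to\Psi$. So the first integral tends to
$$\int\Psi\,(2\chi''-2\chi'/r)\,dr=-8\beta+O(\beta^3).$$
Therefore
$$\big[\kappa\langle v,(J+\Lambda J)\chi\rangle\big]+\Big[\int J\mathcal N\chi\frac{dy}y\Big]=-8\beta\int\varphi\,dt+\mathcal R. \tag{5.9}$$
We bound both terms on the left from below.

*First term.* Decompose
$$J+\Lambda J=\mathcal Z+\mathcal Z_1+(1-\chi(y/K))(J+\Lambda J).$$
By (5.4), $\kappa\langle v,\mathcal Z\rangle\ge\kappa^2$. The function $\mathcal Z_1$ is supported in $\{y\le1/R\}\cup\{R/2\le y\le K\}$, and $\int\mathcal Z_1^2\,y\,dy/a'\le CR^{-3}$. Lemma 6 applies to the third piece. Thus
$$\big[\kappa\langle v,(J+\Lambda J)\chi\rangle\big]\ge[\kappa^2]-C(R^{-1}+K^{-1/4})[\mathcal D]-\mathcal R.$$

*Second term.* Since $|f''(Q+x)-f''(x)|\le C\varsigma$,
$$\mathcal N=f(g)-g+O(\varsigma g^2).$$
We have $|J|/y\le Ca/y^2$. So (5.5) and Lemma 8 bound the contribution of $O(\varsigma g^2)$ by $CR^{-1}[\mathcal D]+o(1)$.

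For $|g|\le C$, the quantity $f(g)-g$ has the sign of $-g$ and size comparable to $|g|^3$. On $(0,\frac12]$, the function $J/y$ has the sign of $-\iota$ and size comparable to $1$. By (5.2),
$$\int_0^{1/2}J\,(f(g)-g)\frac{dy}y\ge C^{-1}A-o(1)\mathcal D.$$
The same integral over $y\ge\frac12$, with the cutoff $\chi$, is at most $C\beta\mathcal D$ in absolute value.

Inserting these bounds in (5.9), we get
$$-8\beta\int\varphi\,dt\ \ge\ C^{-1}[\kappa^2+A]-C\big(R^{-1}+K^{-1/4}+\beta\big)[\mathcal D]-\mathcal R.$$
By (5.8), the right side is at least $-\mathcal R$ once $R,K$ are large and $\beta$ is small. Letting $n\to\infty$ yields
$$8\beta\int\varphi\,dt\le C_{R,K}\,\beta^2.$$
The parameters $R$ and $K$ were chosen independently of $\beta$, so this is false for small $\beta$. The contradiction proves (c) and completes the proof of Theorem 1. ∎
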